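\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\betti}{\beta_1^{(2)}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\FUSF}{FUSF}

\title[Cost and relative cost of unimodular random graphs]{The cost and the relative cost of all unimodular random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

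\begin{abstract}
Grabowski, Jard\'on-S\'anchez and Mellick proved that Property (T) forces a unimodular random graph to have cost one. We show that the cost of every infinite unimodular random graph is one plus its first $\ell^2$-Betti number. More generally, for graphs of finite expected degree we determine the price of connecting any invariant family of pairs of vertices when any other such family is connected for free. It follows that the free uniform spanning forest can be connected by arbitrarily few long-range edges, and that the cost formula holds for unimodular locally compact groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hutchcroft and Pete \cite{HP} proved that infinite Kazhdan groups have cost one. Grabowski, Jard\'on-S\'anchez and Mellick \cite{GJM} extended this to unimodular random graphs (URGs) and to locally compact groups with Property (T). The purpose of this paper is to compute the cost in both settings with no rigidity assumption at all.

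Following \cite{GJM}, the \emph{cost} of an URG $(G,o)$ is the infimum of $\frac12\EE[\deg(H,o)]$ over all unimodular couplings $(G,H,o)$ in which $H$ is a connected graph on the vertex set of $G$. Gaboriau \cite{Gab02} showed that cost is at least one plus the first $\ell^2$-Betti number $\betti$, and asked whether equality holds. For URGs it always does.

\begin{theorem}[See Theorem \ref{thm:urg}]\label{intro:urg}
Every infinite, connected, locally finite URG satisfies
\[
\cost(G,o)=1+\betti(G,o).
\]
If the expected degree is finite, this number is half the expected degree of the free uniform spanning forest $\FUSF$.
\end{theorem}

Thus an infinite URG has cost one exactly when $\betti(G,o)=0$. This identifies the full range of validity of the conclusion of the main theorem of \cite{GJM}.

For groups, equality has been established in many special cases. Besides Kazhdan groups, these include treeable groups \cite{Gab00,Gab02}, higher rank lattices \cite{FMW}, one-relator groups \cite{PW}, free Burnside groups of large odd exponent \cite{DS1} and few-relator random groups \cite{DS2}. The freedom to add randomness in the definition of cost matters. The preprint \cite{OAI} constructs a group of cost one whose Bernoulli action has larger cost, so the formula cannot be expected for each individual equivalence relation.

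Theorem \ref{intro:urg} is one case of a relative formula, which is our main result. We state it for a probability measure preserving countable Borel equivalence relation (pmp cber) $R$ with subrelations $Q\subseteq S\subseteq R$. Let $\rho_R(S\mid Q)$ be the infimal cost of a set of edges which, together with $Q$, connects every $S$-related pair. The edges may be chosen in any class-bijective extension of $R$. Suppose that $R$ is generated by $Q$ and a set $E$ of edges of finite cost. Let $\beta(R\mid Q)$ be the von Neumann dimension of the space of those gradients in $\ell^2(E)$ which come from functions constant on $Q$-classes. It does not depend on $E$.

\begin{theorem}[See Theorem \ref{thm:main}]\label{intro:main}
In this situation,
\[
\rho_R(S\mid Q)=\beta(R\mid Q)-\beta(R\mid S).
\]
\end{theorem}

The subrelations are arbitrary. For instance, $Q$ may be the cluster relation of any invariant percolation, and the case $S=R$ then gives the exact price of connecting that percolation. For the free uniform spanning forest the price is zero.

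\begin{theorem}[See Corollary \ref{cor:fusf}]\label{intro:fusf}
Let $(G,o)$ be an URG of finite expected degree and let $\eps>0$. In a suitable unimodular coupling, $\FUSF$ can be made connected by adding edges of expected degree less than $\eps$.
\end{theorem}

The added edges need not be edges of $G$. We do not settle whether they can be chosen inside $G$, which is \cite[Question 10.12]{LP}. For the same reason, we do not extend beyond Property (T) the sparse connected subgraphs constructed in \cite{HP,GJM}.

We also remove Property (T) from the result of \cite{GJM} on locally compact second countable (lcsc) groups.

\begin{theorem}[See Theorem \ref{thm:lcsc}]\label{intro:lcsc}
Every noncompact unimodular lcsc group $G$ has cost $1+\betti(G)$.
\end{theorem}

We now outline the paper and the proof of Theorem \ref{intro:main}. Call a pair of relations $Q\subseteq T$ \emph{sharp} if the formula of that theorem holds inside $T$ whenever $Q$ is given for free. The precise definition is in Section \ref{sec:prelim}.

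Section \ref{sec:trees} concerns linear equations arranged along a tree. We cut the tree at widely spaced levels of a Gaussian height function. We then show that prescribing zeros along the cuts forces every coordinate to vanish which vanishes on all $\ell^2$-solutions. In Section \ref{sec:amalgam} we deduce that sharpness survives amalgamation with an arbitrary relation, provided that this relation is given for free.

Theorem \ref{intro:main} is proved in Section \ref{sec:main}. We take a nearly optimal generating graph and start with a spanning forest of it. We repeatedly colour the current classes at random and merge adjacent classes of the same colour. To make a merger an amalgamation, we have to buy the \emph{contact relation}, which records the pairs of points of a class that become connected from outside the class. The key observation is that a definite fraction of this purchase is redundant. Near-optimality bounds the total redundancy, and hence the total purchase. We thereby exhaust $R$ by relations which are sharp over a very cheap subrelation. The remaining theorems are derived in Section \ref{sec:apps}.

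Several ingredients come from elsewhere. Independent randomisation of clusters is the basic device of \cite{HP,GJM}. We use Lyons's completeness theorem for determinantal processes \cite{Lyons}, and the almost connectedness of the free minimal spanning forest, due to Lyons, Peres and Schramm \cite{LPS}. Our null pairs are analogous to the zero sets of cocycles studied by Peterson and Thom \cite{PT}. Poulin and Wr\'obel \cite{PW} bound cost by keeping the edges at sparse levels of homomorphisms to $\ZZ$. The shift of the Gaussian field in Section \ref{sec:trees} is an argument of Mermin--Wagner type, and its conclusion resembles threshold saturation for spatially coupled codes \cite{KRU}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cbers and extensions}

Let $R$ be a cber on a standard Borel space $X$ preserving a finite measure $\mu$. Null sets are ignored throughout.

A \emph{bundle} is a standard Borel space $I$ with a countable-to-one Borel map $I\to X$, called the location map. Its \emph{mass} $|I|$ is the $\mu$-integral of the number of elements located at a point. An \emph{edge set} in $R$ is a bundle $E$ whose elements $e$ have a tail $e^-$ and a head $e^+$, which are $R$-related and depend on $e$ in a Borel way. We locate $e$ at $e^+$. By mass transport, locating it elsewhere in the same $R$-class would give the same mass. Borel subsets of $R$ are edge sets.

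We write $Q\vee E$ for the relation generated by a subrelation $Q$ and an edge set $E$. The multigraph $E/Q$ has the $Q$-classes as vertices and $E$ as edges. If $R=Q\vee E$ with $|E|<\infty$, then $R$ is \emph{finitely generated over} $Q$.

All extensions are class-bijective and measure preserving, and lifts to an extension keep their names. Any canonical random decoration of the classes defines an extension. Countably many extensions have a common extension, their fibre product, and a tower of extensions has an inverse limit. Given an extension of a subrelation $T\subseteq R$, we may sample its fibres independently for the different $T$-classes in an $R$-class. This gives an extension of $R$ in which the lift of $T$ extends the given extension. This is a form of co-induction; see \cite{IKT}.

The \emph{amplification} of $R$ by a bundle $P$ of finite mass is the relation $R^+$ on $X\sqcup P$ obtained by adding each point of $P$ to the class of its location. Extensions of $R^+$ are amplifications of extensions of $R$.

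For a subrelation $Q$ and a Borel set $S\subseteq R$, put
\[
\rho_R(S\mid Q):=\inf\{|\Phi| : \Phi\text{ is an edge set in an extension of $R$ and } S\subseteq Q\vee\Phi\}.
\]
The preceding remarks show that $\rho_R$ is unchanged by passing to an extension, and that $\rho_R\le\rho_T$ when $T\subseteq R$. They also show that for subrelations $Q_0\subseteq Q_1\subseteq\cdots$,
\begin{equation}\label{eq:triangle}
\rho_R\Big(\bigcup_n Q_n\Bigm| Q_0\Big)\le\sum_n\rho_R(Q_{n+1}\mid Q_n).
\end{equation}

\subsection{Gradients and dimension}

Let $I$ be a bundle of finite mass. A \emph{field} $V\subseteq\ell^2(I)$ is a measurable choice, for each $R$-class, of a closed subspace of the real $\ell^2$-space on the elements of $I$ located in that class. If $P_V$ denotes the orthogonal projection, then
\[
\dim V:=\int_X\ \sum_{i\text{ located at }x}\langle P_V\delta_i,\delta_i\rangle\,d\mu(x).
\]
This is a von Neumann dimension, and we use its standard properties (see \cite{Gab02}). It is faithful, it is continuous along monotone sequences, and it satisfies rank--nullity for bounded measurable fields of operators. In particular,
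\[
\dim(V\cap V')+\dim\overline{V+V'}=\dim V+\dim V'.
\]
It is unchanged under extensions. A field over a subrelation gives a field over $R$ of the same dimension by taking orthogonal sums.

A real function $u$ on an $R$-class is \emph{$Q$-constant} if it is constant on each $Q$-class. Write $du(e):=u(e^+)-u(e^-)$. For an edge set $E$ of finite mass, let
\[
Z(E;Q):=\{du|_E : u\text{ is $Q$-constant and }du|_E\in\ell^2(E)\}.
\]
This is a field, since it consists of the vectors whose signed sum along every cycle of $E/Q$ is zero.

\begin{lemma}\label{lem:basic}
Let $E$ be an edge set of finite mass.
\begin{enumerate}[(a)]
\item If $Q_n$ increases to $Q$, then $\dim Z(E;Q_n)$ decreases to $\dim Z(E;Q)$.
\item If $\Phi$ is an edge set in $Q\vee E$, then $\dim Z(E;Q\vee\Phi)\ge\dim Z(E;Q)-|\Phi|$.
\item If moreover $|\Phi|<\infty$, then the restriction map $Z(E\sqcup\Phi;Q)\to Z(E;Q)$ is injective and has dense range.
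\end{enumerate}
\end{lemma}

\begin{proof}
The description by cycles gives $Z(E;Q)=\bigcap_nZ(E;Q_n)$, which proves (a).

For the rest we may assume $|\Phi|<\infty$. Choose in a Borel way a path in $E/Q$ between the endpoints of each edge of $\Phi$. After discarding a part of $\Phi$ of arbitrarily small mass, the paths have bounded length. The number of paths through an edge of $E$ is then integrable, so it becomes bounded after discarding another arbitrarily small part. Hence $\Phi$ is an increasing union of sets $\Phi_k$ for which summation along paths is a bounded operator $\ell^2(E)\to\ell^2(\Phi_k)$. Its kernel in $Z(E;Q)$ is $Z(E;Q\vee\Phi_k)$, so rank--nullity and (a) give (b).

In (c), injectivity is clear. The range contains $Z(E;Q\vee(\Phi\setminus\Phi_k))$, whose codimension in $Z(E;Q)$ tends to zero by (b).
\end{proof}

Let $T=Q\vee E$ with $|E|<\infty$, and put $\beta(T\mid Q):=\dim Z(E;Q)$. Call $(x,y)\in T$ a \emph{null pair} if $u(x)=u(y)$ for every $Q$-constant $u$ with $du\in\ell^2(E)$. The null pairs form a subrelation $\cl_T(Q)\supseteq Q$. The difference $u(x)-u(y)$ is a continuous functional of $du$. So by Lemma \ref{lem:basic}(c), neither $\beta(T\mid Q)$ nor $\cl_T(Q)$ depends on $E$. Clearly
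\begin{equation}\label{eq:closure}
\beta(T\mid\cl_T(Q))=\beta(T\mid Q).
\end{equation}

\subsection{Sharp pairs}

We are interested in the inequality
\begin{equation}\label{eq:sharp}
\rho_T(S\mid L)\le\beta(T\mid L)-\beta(T\mid S)\qquad\text{for all subrelations }Q\subseteq L\subseteq S\subseteq T.
\end{equation}

\begin{definition}
Let $T$ be finitely generated over $Q$. The pair $(T,Q)$ is \emph{sharp} if \eqref{eq:sharp} holds with $T$ replaced by any amplification of any extension of $T$. The points added in the amplification are singleton classes of $Q$.
\end{definition}

Sharpness passes to extensions and amplifications, and is preserved when $Q$ is enlarged inside $T$. To verify it we use the following theorem.

\begin{theorem}[{Lyons \cite[Theorem 7.11]{Lyons}}]\label{thm:lyons}
Let $I$ be a countable set, let $V\subseteq\ell^2(I)$ be a closed subspace, and let $B\subseteq I$ be the determinantal process with kernel $P_V$. Almost surely, no nonzero vector of $V$ vanishes on $B$.
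\end{theorem}

The process contains $i$ with probability $\langle P_V\delta_i,\delta_i\rangle$. Applied classwise to a field $V$, it therefore gives a bundle of mass $\dim V$ in an extension.

\begin{lemma}\label{lem:criterion}
Let $T$ be finitely generated over $Q$, and write $T$ as an increasing union of Borel sets $A_k$. Suppose that in every extension we have $\rho_T(\Psi\mid Q\vee\Phi)=0$ whenever $\Phi$ and $\Psi$ are subsets of finite mass of some $A_k$ with $\Psi\subseteq\cl_T(Q\vee\Phi)$. Then \eqref{eq:sharp} holds.
\end{lemma}

\begin{proof}
Write $T=Q\vee E$ with $|E|<\infty$. Write $L$ as an increasing union of relations $L_n=Q\vee\Phi_n$, where $\Phi_n\subseteq A_n$ has finite mass. Let $\Psi\subseteq A_k$ have finite mass, and let $V$ be the closure of the restriction of $Z(E\sqcup\Psi;L_n)$ to $\Psi$. By rank--nullity,
\[
\dim V=\beta(T\mid L_n)-\beta(T\mid L_n\vee\Psi).
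\]
If $B\subseteq\Psi$ is the determinantal process of $V$, then $\Psi\subseteq\cl_T(L_n\vee B)$ by Theorem \ref{thm:lyons}. The hypothesis gives $\rho_T(\Psi\mid L)\le\rho_T(\Psi\mid L_n)\le|B|=\dim V$. Letting $n\to\infty$, we obtain
\[
\rho_T(\Psi\mid L)\le\beta(T\mid L)-\beta(T\mid L\vee\Psi).
\]
Now $S$ is obtained from $L$ by successively adding countably many such sets $\Psi$. The bounds telescope, so \eqref{eq:triangle} finishes the proof.
\end{proof}

In particular, if $T$ has finite classes and is finitely generated over $Q$, then $(T,Q)$ is sharp. Indeed, its amplifications have finite classes too, so in them every gradient is square summable and $\cl(L)=L$ for every $L\supseteq Q$.

\section{Linear systems on trees}\label{sec:trees}

Let $T=U\vee C$ for subrelations $U$ and $C$. Form the bipartite graph with a vertex for each $U$-class and a vertex for each $C$-class. Its edges are the $(U\cap C)$-classes, each joining the two classes which contain it. We say that $U$ and $C$ \emph{split} $T$ if this graph is a forest. Each $T$-class then carries a tree, usually of infinite degree.

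In this section we fix such a splitting and a bundle $I$ of finite mass. For a vertex $w$ of the forest, $I_w$ denotes the set of elements of $I$ located in $w$. For a vector $a$, we write $a|_w$ for its restriction to $I_w$, extended by zero when convenient. We use the same notation for an edge $e$ of the forest.

A \emph{system} is a measurable choice of a closed subspace $Z_w\subseteq\ell^2(I_w)$ for each vertex $w$. A \emph{solution} is a vector $a\in\ell^2(I)$, on one $T$-class, such that $a|_w\in Z_w$ for all $w$. An element $i\in I$ is \emph{null} if every solution vanishes at $i$. The system is \emph{consistent} if for every edge $e$, with endpoints $w$ and $w'$, the restrictions of $Z_w$ and of $Z_{w'}$ to $I_e$ have the same closure.

\begin{theorem}\label{thm:tree}
Let $(Z_w)$ be a system and let $\eps>0$. There are an extension and a set $W\subseteq I$ in it, with $|W|<\eps$, having the following property. Let $(Z'_w)$ be any consistent system on this extension such that $Z'_w\subseteq Z_w$ and all vectors of $Z'_w$ vanish on $W$. Then for every $U$-class $w$, all vectors of $Z'_w$ vanish at the null elements of $(Z_w)$.
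\end{theorem}

We need three lemmas. The first isolates a part of the system which has no solutions. Let $\Sigma$ be the field of solutions of $(Z_w)$. Let $P_e$ be the closure of the restriction of $\Sigma$ to $I_e$, and let $N_e$ be its orthogonal complement in $\ell^2(I_e)$. Put $P:=\bigoplus_eP_e$ and $N:=\bigoplus_eN_e$. Note that $\delta_i\in N$ if $i$ is null. Let $\bar Z_w\subseteq\ell^2(I_w)$ be the closure of the projection of $Z_w$ to $N$.

A subscript $U$ or $C$ will denote the orthogonal sum over all vertices of that type. For example, $\Sigma=Z_U\cap Z_C$.

\begin{lemma}\label{lem:nosol}
We have $\bar Z_U\cap\bar Z_C=0$.
\end{lemma}

\begin{proof}
Let $y\in P$ be orthogonal to both $Z_U\cap P$ and $Z_C\cap P$. For $a\in\Sigma$, the numbers $t_e:=\langle a|_e,y|_e\rangle$ are absolutely summable. Since $a|_w\in Z_w\cap P$, their sum over the edges at any vertex $w$ is zero. Add these equations over all vertices on one side of an edge $e$, with opposite signs for the two types of vertices. Every term but $t_e$ cancels, so $t_e=0$. Thus $y|_e\perp P_e$ for all $e$, and $y=0$.

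Hence $(Z_U\cap P)+(Z_C\cap P)$ is dense in $P$. The two summands intersect in $\Sigma$, so
\[
\dim P=\dim(Z_U\cap P)+\dim(Z_C\cap P)-\dim\Sigma.
\]
It also follows that $\overline{Z_U+Z_C}=P\oplus\overline{\bar Z_U+\bar Z_C}$, so
\[
\dim Z_U+\dim Z_C-\dim\Sigma=\dim P+\dim\bar Z_U+\dim\bar Z_C-\dim(\bar Z_U\cap\bar Z_C).
\]
Finally $\dim Z_U=\dim(Z_U\cap P)+\dim\bar Z_U$, and likewise for $C$. Together these identities give $\dim(\bar Z_U\cap\bar Z_C)=0$.
\end{proof}

The second lemma says that a consistent system can be solved to any finite depth.

\begin{lemma}\label{lem:depth}
Let $(Z'_w)$ be consistent and let $n\ge0$. For a vertex $o$, consider the vectors $a\in\ell^2(I)$ such that $a|_w\in Z'_w$ whenever $\dist(o,w)\le n$. Their restrictions $a|_o$ are dense in $Z'_o$.
\end{lemma}

\begin{proof}
The case $n=0$ is trivial. Assume the statement for $n$ and for vertices of both types. By symmetry, it suffices to prove it for $n+1$ when $o$ is a $U$-class.

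For an edge $e$, let $K_e\subseteq\ell^2(I_e)$ be the common closure in the definition of consistency, and let $w$ be the endpoint of $e$ which is a $C$-class. Consider the square summable vectors supported on $e$ and on the edges lying on the same side of $e$ as $w$. Let $B_e$ be the Hilbert space of those which satisfy the system at all vertices on that side within distance $n$ of $w$. By the inductive hypothesis at $w$, the restriction map $r_e\colon B_e\to K_e$ has dense range.

Let $K_e^k$ be the spectral subspace of $r_er_e^*$ for $[k^{-2},1]$. As $k\to\infty$, these spaces increase to a dense subspace of $K_e$. Each $v\in K_e^k$ has a preimage in $B_e$ of norm at most $k\|v\|$.

The codimension of $\bigoplus_eK_e^k$ in $\bigoplus_eK_e$ tends to zero, and the latter field contains $Z'_U$. So the codimension of $Z'_U\cap\bigoplus_eK_e^k$ in $Z'_U$ tends to zero. Both of these fields are orthogonal sums over $U$-classes. Hence the union over $k$ of the spaces $Z'_o\cap\bigoplus_eK_e^k$ is dense in $Z'_o$. Given a vector in one of these spaces, lift each of its components to the corresponding $B_e$ as above. The lifts have disjoint supports. Their sum is square summable, restricts to the given vector, and satisfies the system within distance $n+1$ of $o$.
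\end{proof}

The third lemma supplies a random height function.

\begin{lemma}\label{lem:height}
Every countable tree carries a canonical random real function $h$ on its vertices, defined up to an additive constant, with the following properties.
\begin{enumerate}[(a)]
\item If $w$ and $w'$ are adjacent, then $\EE|h(w)-h(w')|\le2$.
\item For every vertex $o$ and $t>0$, there is a deterministic function $\varphi$ such that $h$ and $h+\varphi$ have equivalent laws, $\varphi(o)=0$, $\varphi(w)\ge t$ for $w\ne o$, and $\varphi(w)\to\infty$ uniformly as $\dist(o,w)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge0$ put $q_j:=1-2^{-j}$. Let $h_j$ be the centred Gaussian Markov chain on the tree with covariance $q_j^{\dist(w,w')}$, where $0^0=1$. Take these fields to be independent, and define $h$ by
\[
h(w)-h(w'):=\sum_{j\ge0}\big(h_j(w)-h_j(w')\big).
\]
For adjacent vertices the variance is $\sum_j2(1-q_j)=4$. This gives almost sure convergence and (a).

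Put $t_0:=t$ and $t_j:=1/j$ for $j\ge1$. Since $\sum_jt_j^2<\infty$, we may tilt the joint law by the positive density $\exp\big(-\sum_j(t_jh_j(o)+t_j^2/2)\big)$. This shifts each $h_j$ by $-t_jq_j^{\dist(o,\cdot)}$. Modulo constants, it therefore shifts $h$ by
\[
\varphi(w):=\sum_{j\ge0}t_j\big(1-q_j^{\dist(o,w)}\big).
\]
The series converges because $1-q_j^m\le m2^{-j}$. Its first term equals $t$ when $w\neq o$. It tends to infinity with the distance because $\sum_jt_j=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Sample $h$ on the tree of each $T$-class. Given an integer $M\ge1$, sample also a uniformly random translate of $M\ZZ$, which we call the grid. The pair consisting of $h$ and the grid is defined up to simultaneous translation.

An edge is \emph{cut} if a grid point lies between the heights of its endpoints. The components of the tree with the cut edges removed are the \emph{slabs}. On a slab, $h$ varies by less than $M$. Let $W_M$ be the union of the sets $I_e$ over the cut edges $e$. By Lemma \ref{lem:height}(a),
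\[
|W_M|\le2|I|/M.
\]

For a $U$-class $o$, let $\Lambda_o^M(h)$ be the closure of the set of restrictions $a|_o$ of vectors $a\in N$ such that
\begin{enumerate}[(i)]
\item $a|_w=0$ for every vertex $w\ne o$ with $h(w)<h(o)+1$, and
\item $a|_w\in\bar Z_w$ for every vertex $w$ with $h(w)\le h(o)+M$.
\end{enumerate}
Put $\Lambda_o(h):=\bigcap_M\Lambda_o^M(h)$. These spaces do not involve any grid.

\medskip
\noindent\emph{Step 1: almost surely, $\Lambda_o(h)=0$.}
Let $\lambda$ be the dimension of $\bigoplus_o\Lambda_o(h)$. Fix $M$ and a grid of spacing $M$, and consider the field
\[
A:=\overline{\bar Z_U+\ell^2(W_M)}\ \cap\ \overline{\bar Z_C+\ell^2(W_M)}.
\]
By Lemma \ref{lem:nosol}, $\dim A\le2|W_M|$.

Define the \emph{level} of a vertex $w$ to be the integer part of the distance from $h(w)$ down to the grid. For $0\le k\le M$, let $A_k$ consist of the vectors in $A$ which vanish on all $U$-classes of level less than $k$. Let $r_k$ be the map on $A_k$ given by restriction to the $U$-classes of level $k$. Its kernel is $A_{k+1}$, and $A_M=0$. So $\dim A$ is the sum of the dimensions of the closures of the ranges of $r_0,\dots,r_{M-1}$.

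Let $o$ be a $U$-class of level $k$, and let $a$ satisfy (i) and (ii). Let $a'$ agree with $a$ on the edges of the slab of $o$, and vanish elsewhere. Condition (ii) applies at every vertex of this slab, so $a'\in A$. Any other vertex $w$ of the slab of level at most $k$ has $h(w)<h(o)+1$. So by (i), $a'\in A_k$, and $r_ka'$ is the vector $a|_o$ with its coordinates in $W_M$ set to zero.

It follows that the closure of the range of $r_k$ contains the projection of $\Lambda_o(h)$ to $\ell^2(I\setminus W_M)$, for every $o$ of level $k$. Summing over $k$ gives $\dim A\ge\lambda-|W_M|$. Hence $\lambda\le3|W_M|$, and letting $M\to\infty$ we find that $\lambda=0$.

\medskip
\noindent\emph{Step 2: the set $W$.}
Choose an integer $K$ with $2|I|/K<\eps$. Take the extension given by $h$ and a grid of spacing $K$, and put $W:=W_K$. Slabs now refer to this grid. Let $(Z'_w)$ be as in the statement, let $o$ be a $U$-class, and let $\varphi$ be given by Lemma \ref{lem:height}(b) with $t=K+1$. We claim that
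\begin{equation}\label{eq:claim}
\text{the projection of $Z'_o$ to $N$ is contained in $\Lambda_o(h+\varphi)$.}
\end{equation}

Fix $M$, and choose $n$ so that $\varphi>K+M$ at distance $n+1$ from $o$. Let $a\in\ell^2(I)$ satisfy $a|_w\in Z'_w$ whenever $\dist(o,w)\le n$. Keep $a$ on those edges of the slab of $o$ which have an endpoint within distance $n$ of $o$, and set it to zero elsewhere. Let $\bar a$ be the projection of the result to $N$.

The vector $a$ already vanishes on the cut edges at every vertex within distance $n$ of $o$. Therefore $\bar a|_o$ is the projection of $a|_o$ to $N$. For the same reason $\bar a|_w\in\bar Z_w$ for all $w$, except possibly for vertices of the slab at distance $n+1$. Moreover, $\bar a|_w=0$ for vertices outside the slab. For $w$ in the slab,
\[
(h+\varphi)(w)-(h+\varphi)(o)>\varphi(w)-K.
\]
The right-hand side is at least $1$ if $w\ne o$, and exceeds $M$ at distance $n+1$. So $\bar a$ satisfies (i) and (ii) for the height function $h+\varphi$. Since $M$ was arbitrary, Lemma \ref{lem:depth} gives \eqref{eq:claim}.

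Finally, condition on a point of the original space $X$, and let $o$ be its $U$-class. The tree, the spaces $N$ and $\bar Z_w$, and the function $\varphi$ are then deterministic. The laws of $h$ and $h+\varphi$ are equivalent, so Step 1 shows that $\Lambda_o(h+\varphi)=0$ almost surely. By \eqref{eq:claim}, $Z'_o$ is orthogonal to $N$, and hence vanishes at every null element.
\end{proof}

\section{Sharpness for amalgams}\label{sec:amalgam}

We now apply Theorem \ref{thm:tree} to a system of gradients.

\begin{theorem}\label{thm:amalgam}
Suppose that $U$ and $C$ split $T$. If $(U,U\cap C)$ is sharp, then $(T,C)$ is sharp.
\end{theorem}

\begin{proof}
The hypotheses pass to extensions. They also pass to amplifications: the new points join the $U$-classes of their locations and are singletons for $C$, which only adds leaves to the forest. So it suffices to prove \eqref{eq:sharp} for $(T,C)$ itself.

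Choose an edge set $F$ of finite mass with $U=(U\cap C)\vee F$. Then $T=C\vee F$. We apply Lemma \ref{lem:criterion}, taking for $A_k$ the set of pairs $(x_0,x_k)$ joined by a chain $x_0,\dots,x_k$ in which consecutive points are $U$-related or $C$-related. Let $\Phi,\Psi\subseteq A_k$ have finite mass, put $L_0:=C\vee\Phi$, and suppose that $\Psi\subseteq\cl_T(L_0)$. We must show that $\rho_T(\Psi\mid L_0)=0$.

\medskip
\noindent\emph{Step 1: the system.}
For each $\gamma\in\Phi\sqcup\Psi$ choose, in a Borel way, a chain $x_0,\dots,x_k$ from its tail to its head. Let $(\gamma,j)$ be an edge with tail $x_0$ and head $x_j$. Consider the edge set of finite mass
\[
I:=F\sqcup\big((\Phi\sqcup\Psi)\times\{0,\dots,k\}\big).
\]
Recall that edges are located at their heads. For a subrelation $L\supseteq C$ of $T$, define a system by
\[
Z_w(L):=\{du|_{I_w} : u\text{ is $L$-constant and }du|_{I_w}\in\ell^2(I_w)\}.
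\]
As before, these spaces are closed because they are defined by cycle conditions.

We claim that $(\psi,k)$ is null for the system $(Z_w(L_0))$ whenever $\psi\in\Psi$. Let $a$ be a solution. For each $U$-class $w$, choose an $L_0$-constant function $u_w$ with $du_w=a$ on $I_w$. Its restriction to $w$ is $(U\cap C)$-constant. Since the classes are arranged in a tree, we may add constants to these restrictions so that together they form a $C$-constant function $u$ on the $T$-class. Then $du=a$ on $F$.

Along the chain of $\gamma$ we have
\[
a(\gamma,j+1)-a(\gamma,j)=u(x_{j+1})-u(x_j).
\]
Indeed, the two edges on the left have the same tail. If their heads lie in one $U$-class $w$, the identity follows from $a=du_w$ on $I_w$. If their heads lie in one $C$-class, both sides vanish. Since $a(\gamma,0)=0$, we get $a(\gamma,k)=du(\gamma)$.

For $\gamma\in\Phi$ the edge $(\gamma,k)$ joins $L_0$-related points, so $du(\gamma)=a(\gamma,k)=0$. Thus $u$ is $L_0$-constant, with $du\in\ell^2(F)$. As $\Psi\subseteq\cl_T(L_0)$, we obtain $a(\psi,k)=du(\psi)=0$ for $\psi\in\Psi$. This proves the claim.

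\medskip
\noindent\emph{Step 2: a saturated subrelation.}
Fix $\eps>0$. Pass to the extension and the set $W\subseteq I$ which Theorem \ref{thm:tree} provides for $(Z_w(L_0))$. On this space, the subrelations $S\subseteq T$ with $\rho_T(S\mid L_0\vee W)=0$ are closed under countable joins. So there is a largest one modulo null sets, which we call $L$. By \eqref{eq:triangle}, we have $\rho_T(L\mid L_0)<\eps$, and for Borel $S\subseteq T$,
\begin{equation}\label{eq:saturated}
\rho_T(S\mid L)=0\quad\Longrightarrow\quad S\subseteq L.
\end{equation}
It remains to show that $\Psi\subseteq L$. We first draw two consequences of \eqref{eq:saturated}.

\begin{enumerate}[(A)]
\item Two distinct $L$-classes are joined by only finitely many edges of $I$.
\item Let $w$ be a $U$-class. Consider the $L$-classes which contain a point of $w$ or the tail of an edge of $I_w$. Any two of them are separated by an $L$-constant function $u$ with $du\in\ell^2(I_w)$.
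\end{enumerate}

For (A), observe that Bernoulli percolation on $I$, with any positive parameter, almost surely connects all pairs of $L$-classes that are joined by infinitely many edges.

For (B), let $U^+$ be the amplification of $U$ by the bundle $I$. Define $\pi\colon X\sqcup I\to X$ by $\pi(x)=x$ on $X$ and $\pi(i)=i^-$ on $I$, and put
\[
L^+:=\{(y,y')\in U^+ : (\pi(y),\pi(y'))\in L\}.
\]
This relation contains $U\cap C$. Let $I^+$ be the edge set which has, for each $i\in I$, an edge from the new point $i$ to its location $i^+$. For $f\in F$, the new point $f$ is $L^+$-related to $f^-$, and hence $U^+=L^+\vee I^+$. The map $\pi$ sends $I^+$ to $I$, and the $L^+$-constant functions on a $U^+$-class are exactly the functions $u\circ\pi$ with $u$ being $L$-constant. So (B) says that $\cl_{U^+}(L^+)=L^+$.

By sharpness of $(U,U\cap C)$ and \eqref{eq:closure}, we have $\rho_{U^+}(\cl_{U^+}(L^+)\mid L^+)=0$. Co-induce the extensions witnessing this to $T$, and apply $\pi$ to the endpoints of the witnessing edges. This preserves their mass. So the image of $\cl_{U^+}(L^+)$ under $\pi$ satisfies the hypothesis of \eqref{eq:saturated}, and lies in $L$. This proves (B).

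\medskip
\noindent\emph{Step 3: the system $(Z_w(L))$ is consistent.}
Let $e$ be an edge of the forest. It is a $(U\cap C)$-class, so it is contained in a single $L$-class $v$. For an $L$-class $z\ne v$, let $I_{e,z}$ be the set of edges of $I_e$ with tail in $z$. By (A), it is finite. Let $K_e$ be the closed span of the indicator functions of the sets $I_{e,z}$.

For either endpoint $w$ of $e$, the restriction of $Z_w(L)$ to $I_e$ is clearly contained in $K_e$. We show that it contains the indicator of each nonempty $I_{e,z}$. For this it is enough to find an $L$-constant function $g$, with $dg\in\ell^2(I_w)$, which equals $1$ on $z$, and $0$ on $v$ and on all the other classes containing tails of $I_e$.

If $w$ is a $C$-class, then all heads of $I_w$ lie in $v$. By (A), we may take $g$ to be the indicator of $z$.

If $w$ is a $U$-class, use (B) to choose $u$ with $u(z)=1$ and $u(v)=0$. Since $du\in\ell^2(I_e)$, only finitely many classes $z_1,\dots,z_m$ other than $z$ contain a tail of $I_e$ and have $u>1/2$. Use (B) again to choose $u_j$ with $u_j(z)=1$ and $u_j(z_j)=0$. Then
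\[
g:=\max\{0,\min\{2u-1,u_1,\dots,u_m\}\}
\]
has the required properties. This proves consistency.

\medskip
The spaces $Z_w(L)$ are contained in $Z_w(L_0)$ and vanish on $W$. By Theorem \ref{thm:tree} and Step 1, for every $\psi\in\Psi$ the space $Z_w(L)$ vanishes at $(\psi,k)$, where $w$ is the $U$-class of the head of $\psi$. By (B), the endpoints of $\psi$ are $L$-related. Thus $\rho_T(\Psi\mid L_0)<\eps$, and $\eps$ was arbitrary.
\end{proof}

\section{The relative cost formula}\label{sec:main}

This section is devoted to our main theorem.

\begin{theorem}\label{thm:main}
Let $R$ be a cber preserving a finite measure, finitely generated over a subrelation $Q$. For every subrelation $S$ with $Q\subseteq S\subseteq R$,
\[
\rho_R(S\mid Q)=\beta(R\mid Q)-\beta(R\mid S).
\]
In particular, $\rho_R(R\mid Q)=\beta(R\mid Q)$.
\end{theorem}

\subsection{Merging classes of the same colour}

The next proposition describes one step of the construction. In its statement, $d$ is the dimension lost in the step, and $s/2$ is the amount saved through redundancy.

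\begin{proposition}\label{prop:step}
Let $F,Y\subseteq R$ have finite mass, let $T=Q\vee F$, and suppose that $(T,Q)$ is sharp. Let $0<\theta<1$. There are numbers $p,d,s\ge0$ with
\[
\frac{\theta}{1+2|F|}\le p\le1\qquad\text{and}\qquad d\le4s+\theta p,
\]
and a subrelation $\widehat Q\supseteq Q$ in an extension of $R$, such that the following hold for $\widehat T:=\widehat Q\vee F$.
\begin{enumerate}[(a)]
\item The pair $(\widehat T,\widehat Q)$ is sharp.
\item $\beta(\widehat T\mid\widehat Q)=\beta(T\mid Q)-d$.
\item $\rho_R(\widehat Q\mid Q)\le|(Y\cap\widehat Q)\setminus Q|+d-s/2$.
\item $|Y\setminus\widehat Q|\le(1-p)|Y\setminus Q|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give the $T$-classes independent uniform labels in $[0,1)$. In this proof, each step of a \emph{path} is either a $T$-related pair or an edge of $Y$, traversed in either direction.

Let $K$ be a $T$-class and let $J\subseteq[0,1)$ be an interval. A \emph{$J$-excursion} from $K$ is a path such that
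\begin{itemize}
\item its first and last steps are edges of $Y$,
\item its two endpoints lie in $K$, and
\item all its other points lie in classes different from $K$ whose labels are in $J$.
\end{itemize}
A single edge of $Y$ with both endpoints in $K$ counts as an excursion. The \emph{contact relation} $S_K^J$ is the equivalence relation on $K$ generated by the pairs of endpoints of $J$-excursions.

\medskip
\noindent\emph{Choice of the number of colours.}
The field $Z(F;Q)$ is an orthogonal sum over $T$-classes. For an edge $f\in F$ in $K$, consider the diagonal entry at $f$ of the projection onto $Z(F;Q)$. Let $\delta(f,J)\in[0,1]$ be the amount by which it decreases when $Q$ is replaced by $Q\vee S_K^J$.

This quantity does not involve the label of $K$, and its law depends on $J$ only through the length of $J$. Let $D(p)\in[0,|F|]$ be the integral over $F$ of $\EE\,\delta(f,J)$, for $J$ of length $p$. We will use the following consequence.

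\begin{enumerate}
\item[$(*)$] Suppose that we add $S_K^{J(K)}$ to $Q$ on each class $K$ whose label lies in a given set of Lebesgue measure $q$, where $J(K)$ has length $p$ and is determined by the label of $K$. Then $\beta(T\mid\cdot)$ drops by $qD(p)$. The drops caused by disjoint sets of labels add.
\end{enumerate}

Suppose that $D(p)>4D(p/2)+\theta p$ for each of $p=1,\frac12,\dots,2^{-m}$. Then
\[
\theta2^{-m}<D(2^{-m})\le4^{-m}|F|,
\]
so $2^m<|F|/\theta$. Hence there is a power $p$ of $1/2$ with $\theta/(1+2|F|)\le p\le1$ such that
\[
D(p)\le4D(p/2)+\theta p.
\]
Fix this $p$, and put $d:=D(p)$ and $s:=D(p/2)$.

Divide $[0,1)$ into intervals of length $p$. The \emph{colour} $J(K)$ of $K$ is the interval containing its label. Let $\widehat Y$ be the set of edges of $Y\setminus Q$ whose endpoints lie in classes of the same colour. Define
\[
S:=\bigcup_KS_K^{J(K)},\qquad Q':=Q\vee S\subseteq T,\qquad\widehat Q:=Q'\vee\widehat Y.
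\]
Then (d) is immediate. We have $\widehat T=T\vee\widehat Y$, and all $T$-classes in a $\widehat T$-class have the same colour.

\medskip
\noindent\emph{Proof of (a) and (b).}
Fix a $T$-class $K$. For a point $y$ in the $\widehat T$-class of $K$, choose a path from $y$ to $K$ using $T$-related pairs and edges of $\widehat Y$. Let $\pi_K(y)$ be the $Q'$-class of the first point of this path in $K$. This does not depend on the path. Indeed, for $y\notin K$, two such paths stopped at $K$ combine into a $J(K)$-excursion.

The map $\pi_K$ is constant on every $T$-class other than $K$, and on every $Q'$-class. It also takes the same value at both ends of every edge of $\widehat Y$. For an edge inside $K$, this is because the edge is itself an excursion. Hence $\pi_K$ is constant on $\widehat Q$-classes, while it separates distinct $Q'$-classes in $K$.

It follows that $T\cap\widehat Q=Q'$. It also follows that $T$ and $\widehat Q$ split $\widehat T$. A simple cycle through $K$ in the bipartite graph would leave and enter $K$ through different $Q'$-classes, whereas $\pi_K$ is constant along the rest of the cycle. The pair $(T,Q')$ is sharp, so Theorem \ref{thm:amalgam} gives (a).

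If $u$ is a $Q'$-constant function on $K$, then $u\circ\pi_K$ is $\widehat Q$-constant. Its gradient agrees with $du$ on the edges of $F$ in $K$, and vanishes on the other edges of $F$. Therefore $Z(F;\widehat Q)=Z(F;Q')$. Together with $(*)$, this gives (b).

\medskip
\noindent\emph{Proof of (c).}
Let $J'(K)$ be the left half of $J(K)$. Call $K$ \emph{early} if its label lies in $J'(K)$, and \emph{late} otherwise. Put
\[
S_1:=\bigcup_{K\text{ early}}S_K^{J(K)},\qquad S_2:=\bigcup_{K\text{ late}}S_K^{J'(K)}.
\]
Both sets are contained in $S$. We claim that
\begin{equation}\label{eq:free}
S_2\subseteq Q\vee S_1\vee\widehat Y.
\end{equation}

Take a $J'(K)$-excursion from a late class $K$. By shortening it, we may assume that it passes through distinct early classes $K_1,\dots,K_m$, taking at most one $T$-step in each. All its other steps are edges of $Y$ which lie in $\widehat Y$ or in $Q$. Close it up by a $T$-step in $K$. The part of the resulting cycle which runs from its exit from $K_j$ back to its entry into $K_j$ is a $J(K_j)$-excursion from $K_j$. So the step taken in $K_j$ belongs to $S_1$. This proves \eqref{eq:free}.

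We now build $\widehat Q$ in three stages. By sharpness of $(T,Q)$ and $(*)$,
\[
\rho_R(Q\vee S_1\mid Q)\le d/2.
\]
Next we add $\widehat Y$ at the price $|\widehat Y|$. By \eqref{eq:free}, this also provides $S_2$. Finally, by sharpness and $(*)$ again,
\[
\rho_R(Q'\mid Q\vee S_1\vee S_2)\le\beta(T\mid Q\vee S_1\vee S_2)-\beta(T\mid Q')=d-\frac d2-\frac s2.
\]
Since $\widehat Y\subseteq(Y\cap\widehat Q)\setminus Q$, adding the three prices gives (c).
\end{proof}

\subsection{Iterating from a nearly optimal graph}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $S\subseteq Q\vee\Phi$ in some extension, then Lemma \ref{lem:basic}(b) gives
\[
\beta(R\mid S)\ge\beta(R\mid Q\vee\Phi)\ge\beta(R\mid Q)-|\Phi|.
\]
This is the lower bound for $\rho_R(S\mid Q)$.

For the upper bound we use Lemma \ref{lem:criterion} with $A_k=R$. Since $R$ and $Q$ are arbitrary, it suffices to prove that $\rho_R(\Psi\mid Q)=0$ for every $\Psi\subseteq\cl_R(Q)$ of finite mass.

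Put $c:=\rho_R(R\mid Q)<\infty$ and fix $0<\eta<1$. After passing to an extension, we have $R=Q\vee H$ with $|H|<c+\eta$.

We may assume that $H$ is a matching. To arrange this, amplify both $R$ and $Q$ by two copies of $H$, one located at the tails and one at the heads, and let each edge join its own two copies. The $Q$-classes before and after correspond bijectively. Edge sets can be moved in both directions without changing their mass, using the inclusion and the location map. So $c$, $\rho_R(\Psi\mid Q)$ and the null pairs in $X$ are unchanged.

\medskip
\noindent\emph{The initial forest.}
Give the edges of $H$ independent uniform labels in $[0,1]$. Let $Y$ be the set of edges whose endpoints are joined in $H/Q$ by a path, possibly empty, of edges with smaller labels. Put $F:=H\setminus Y$. Then $F/Q$ is a forest, namely the free minimal spanning forest of $H/Q$.

We check that $|F|\ge c$; compare \cite{LPS}. For $\delta>0$, let $Y_\delta$ be the set of $e\in Y$ whose endpoints are not joined in $H/Q$ by edges with labels at least $\delta$ below that of $e$. Paths are finite, so $|Y_\delta|\to0$ as $\delta\to0$. Induction over the label intervals $[j\delta,(j+1)\delta)$ shows that $H\subseteq Q\vee F\vee Y_\delta$. Hence $|F|\ge c$, and so
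\[
|Y|<\eta.
\]

Put $Q_0:=Q$ and $T_0:=Q\vee F$. As $F/Q$ is a forest, $\beta(T_0\mid Q_0)=|F|$. Let $U$ be the relation generated by the matching $F$. Its classes have at most two points, $U\cap Q$ is equality, and $U$ and $Q$ split $T_0$. By Theorem \ref{thm:amalgam}, the pair $(T_0,Q_0)$ is sharp.

\medskip
\noindent\emph{The iteration.}
Apply Proposition \ref{prop:step} repeatedly, with the same $F$ and $Y$. This gives sharp pairs $(T_n,Q_n)$ with $T_n=Q_n\vee F$, and numbers $\theta_n,p_n,d_n,s_n$ for the step from $Q_n$ to $Q_{n+1}$.

We choose the $\theta_n$ in rounds $j=1,2,\dots$. In round $j$ we use $\theta=2^{-j-1}\eta$, until the sum of the $p_n$ in that round first reaches $1$. The lower bound on $p$ makes each round finite, and the sum over a round is at most $2$. Therefore
\[
\sum_np_n=\infty\qquad\text{and}\qquad\sum_n\theta_np_n\le\eta.
\]
We work in the inverse limit of the extensions, and put $Q_\infty:=\bigcup_nQ_n$. By Proposition \ref{prop:step}(d), $Y\subseteq Q_\infty$. In particular, $T_n$ increases to $R$.

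Parts (b) and (c) of the proposition give, for every $N$,
\begin{align}
\beta(T_N\mid Q_N)&=|F|-\sum_{n<N}d_n,\label{eq:dims}\\
\rho_R(Q_N\mid Q)&\le|Y\cap Q_N|+\sum_{n<N}\Big(d_n-\frac{s_n}2\Big).\label{eq:core}
\end{align}
We can generate $R$ over $Q$ by obtaining first $Q_N$, then $T_N$, and then the remaining edges of $Y$. By sharpness, the price of the second stage is at most \eqref{eq:dims}. Thus
\[
c\le\rho_R(Q_N\mid Q)+\beta(T_N\mid Q_N)+|Y\setminus Q_N|\le|H|-\frac12\sum_{n<N}s_n.
\]
Since $|H|<c+\eta$, we get $\sum_ns_n\le2\eta$. Consequently
\[
\sum_nd_n\le4\sum_ns_n+\sum_n\theta_np_n\le9\eta,
\]
and \eqref{eq:core} yields
\begin{equation}\label{eq:cheap}
\rho_R(Q_N\mid Q)\le10\eta\qquad\text{for all }N.
\end{equation}

\medskip
\noindent\emph{Conclusion.}
Put $\Psi_N:=\Psi\cap T_N$. By \eqref{eq:cheap} and the sharpness of $(T_N,Q_N)$,
\[
\rho_R(\Psi\mid Q)\le10\eta+\dim Z(F;Q_N)-\dim Z(F;Q_N\vee\Psi_N)+|\Psi\setminus\Psi_N|.
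\]
As $N\to\infty$, the last term tends to zero. By Lemma \ref{lem:basic}(a), the difference of dimensions tends to $\dim Z(F;Q_\infty)-\dim Z(F;Q_\infty\vee\Psi)$.

This limit is zero. Indeed, let $u$ be $Q_\infty$-constant with $du\in\ell^2(F)$. Then $du$ vanishes on $Y$, so $du\in\ell^2(H)$. As $\Psi\subseteq\cl_R(Q)$, the function $u$ is $(Q_\infty\vee\Psi)$-constant.

Hence $\rho_R(\Psi\mid Q)\le10\eta$. Since $\eta$ was arbitrary, the proof is complete.
\end{proof}

\section{URGs and locally compact groups}\label{sec:apps}

We first treat the cost of a whole relation, with no finite generation assumption. Let $R$ be a pmp cber and let $\Delta$ be the equality relation. Then $\rho_R(R\mid\Delta)$ is the infimum of the costs of the extensions of $R$. The infimum is attained on a fibre product, because cost does not increase under extensions.

We recall two facts from \cite[Section 3]{Gab02}. Consider the complex having a simplex on every finite subset of an $R$-class. Exhaust it by Borel subcomplexes $\Sigma_1\subseteq\Sigma_2\subseteq\cdots$ of bounded degree, each with vertex set $X$. For $i\le j$, let $\nabla(i,j)$ be the dimension of the closure of the image of the map on reduced $\ell^2$-homology $\bar H_1^{(2)}(\Sigma_i)\to\bar H_1^{(2)}(\Sigma_j)$. First, for any such exhaustion,
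\begin{equation}\label{eq:betti}
\betti(R)=\lim_i\lim_j\nabla(i,j).
\end{equation}
In particular, $\betti$ is unchanged under extensions. Second, if the classes of $R$ are infinite, then $\cost(R)\ge1+\betti(R)$.

\begin{theorem}\label{thm:cber}
Every pmp cber $R$ with infinite classes has an extension of cost $1+\betti(R)$, and no extension of smaller cost.
\end{theorem}

\begin{proof}
By the facts just recalled, we only need to show that $\rho_R(R\mid\Delta)\le1+\betti(R)$. Let $E_j$ be the set of edges of $\Sigma_j$, each given one orientation, and let $R_j$ be the relation it generates. Put $E_0:=\varnothing$ and $R_0:=\Delta$. For $i\le j$, the number
\[
a(i,j):=\beta(R_j\mid\Delta)-\beta(R_j\mid R_i)
\]
is the rank of the restriction map $Z(E_j;\Delta)\to\ell^2(E_i)$. It decreases in $j$ to a limit $a_i$.

The adjoint of this restriction map is the orthogonal projection $\ell^2(E_i)\to Z(E_j;\Delta)$, and it has the same rank. Gradients are orthogonal to the boundaries of triangles. So on the $\ell^2$-cycles of $\Sigma_i$, the projection factors through $\bar H_1^{(2)}(\Sigma_j)$. The $\ell^2$-cycles have codimension at most $\mu(X)=1$ in $\ell^2(E_i)$. Hence $a(i,j)\le1+\nabla(i,j)$.

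By Theorem \ref{thm:main}, for $j>i$ we have
\[
\rho_R(R_{i+1}\mid R_i)\le\rho_{R_j}(R_{i+1}\mid R_i)=a(i+1,j)-a(i,j).
\]
Let $j\to\infty$ and sum over $i$, using \eqref{eq:triangle} and $a_0=0$. We obtain $\rho_R(R\mid\Delta)\le\lim_ia_i\le1+\betti(R)$.
\end{proof}

Every URG, and every unimodular coupling, is realised by a pmp cber with the corresponding Borel graphs; see \cite[Section 9]{AL}. We define $\betti(G,o)$ to be the first $\ell^2$-Betti number of a realisation. It does not depend on the realisation, since the exhaustion in \eqref{eq:betti} can be defined in terms of distances and degrees in $G$.

\begin{theorem}\label{thm:urg}
Every infinite, connected, locally finite URG satisfies $\cost(G,o)=1+\betti(G,o)$. If its expected degree is finite, then also $\cost(G,o)=\frac12\EE[\deg(\FUSF,o)]$.
\end{theorem}

\begin{proof}
Let $R$ realise $(G,o)$. A graphing of an extension of $R$ gives a unimodular coupling $(G,H,o)$ with $H$ connected. Conversely, a realisation of such a coupling is a realisation of $(G,o)$ in which $H$ is a graphing. The first assertion therefore follows from Theorem \ref{thm:cber}. This also shows that $\cost(G,o)=\rho_R(R\mid\Delta)$.

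Suppose that the expected degree is finite, and let $E$ be the edge set of $G$, with one orientation for each edge. By Theorem \ref{thm:main}, $\rho_R(R\mid\Delta)=\dim Z(E;\Delta)$. The space $Z(E;\Delta)$ is the orthogonal complement of the finite cycles, and $\FUSF$ is its determinantal process \cite[Section 7]{BLPS}. So this dimension is half the expected degree of $\FUSF$.
\end{proof}

\begin{corollary}\label{cor:fusf}
Let $(G,o)$ be a connected URG of finite expected degree and let $\eps>0$. There is a unimodular coupling $(G,\FUSF,\Phi,o)$, where $\Phi$ is a graph on the vertex set of $G$, such that $\EE[\deg(\Phi,o)]<\eps$ and $\FUSF\cup\Phi$ is connected.
\end{corollary}

\begin{proof}
Let $R$ realise $(G,\FUSF,o)$, and let $Q$ be the relation generated by the forest. By Theorem \ref{thm:lyons}, no nonzero vector of $Z(E;\Delta)$ vanishes on the forest. Thus $\beta(R\mid Q)=0$, and Theorem \ref{thm:main} gives $\rho_R(R\mid Q)=0$.
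\end{proof}

We finish with locally compact groups. Let $G$ be a noncompact unimodular lcsc group. A cross-section of intensity $\iota$ for an essentially free pmp action of $G$ carries a pmp cber $R$ with infinite classes. The cost of the action is $1+\iota(\cost(R)-1)$, and $\cost(G)$ is the infimum over all such actions. This agrees with the definition by point processes used in \cite{GJM}; see \cite{AM}. The intensity and $\betti(G)$ are computed with respect to the same Haar measure, which we take to be counting measure if $G$ is discrete.

\begin{theorem}\label{thm:lcsc}
Every noncompact unimodular lcsc group $G$ satisfies $\cost(G)=1+\betti(G)$, and the infimum is attained.
\end{theorem}

\begin{proof}
Kyed, Petersen and Vaes \cite[Theorem A]{KPV} proved that $\betti(G)=\iota\,\betti(R)$ for ergodic essentially free actions. The same identity follows for all essentially free actions by ergodic decomposition. So Gaboriau's inequality gives $\cost(G)\ge1+\betti(G)$.

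Conversely, fix an ergodic essentially free action and a cross-section relation $R$. By Theorem \ref{thm:cber}, $R$ has an extension of cost $1+\betti(R)$. As in the corresponding argument of \cite{GJM}, we use that every class-bijective extension of $R$ is the cross-section relation, with the same intensity, of an extension of the action \cite[Proposition 8.3]{BHI}. That action has cost $1+\iota\,\betti(R)=1+\betti(G)$.
\end{proof}

\end{document}
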